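# A short proof of sublinear monotonicity testing on the hypergrid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Black, Chakrabarty and Seshadhri proved that monotonicity of $f:[n]^d\to\{0,1\}$ can be tested with $d^{5/6}\varepsilon^{-4/3}\,\mathrm{polylog}(nd)$ queries. We give a short, self-contained proof. We average $f$ along a random upward path and apply two elementary inequalities to the average, one about projections and one about entropy. The argument gives more: $\widetilde O(\sqrt d/\varepsilon^2)$ queries suffice for every $n$. This improves the best known bound, $d^{1/2+o(1)}/\varepsilon^2$.

## 1. Introduction

Order $[n]^d$ coordinatewise, and let $\varepsilon\in(0,1)$. A function $f:[n]^d\to\{0,1\}$ is *$\varepsilon$-far* if it differs from every monotone Boolean function on at least an $\varepsilon$ fraction of the points. A *tester* is a randomized algorithm that queries $f$ non-adaptively, always accepts a monotone $f$, and rejects an $\varepsilon$-far $f$ with probability greater than $2/3$. Logarithms in asymptotic bounds are taken to be at least $1$.

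We reprove the following theorem.

**Theorem 1** (Black, Chakrabarty, Seshadhri [1, Theorem 1.1]). *There is a tester making*
$$O\big(d^{5/6}\,\log^{3/2}d\;(\log n+\log d)^{4/3}\,\varepsilon^{-4/3}\big)$$
*queries.*

### Previous work

Testers with query complexity roughly linear in $d$ appear in [6, 7, 8, 9]. On the hypercube ($n=2$), Chakrabarty and Seshadhri [10] gave the first $o(d)$ tester. Khot, Minzer and Safra [11] then reached $\widetilde O(\sqrt d/\varepsilon^2)$ through a directed Talagrand inequality. Already on the hypercube, testers need $\Omega(\sqrt d)$ queries [12].

The proof of Theorem 1 in [1] goes through a directed Margulis inequality. It uses extremal violation matchings, alternating paths, a rematching lemma and a generalized Lehman–Ron routing theorem. The analysis of the tester also needs a Fourier bound on total influence, a persistence lemma and a reduction to the case where $n$ is a power of two.

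Later work improved the bound in three ways.

- Domain reduction [2, 13], combined with Theorem 1, removes the dependence on $n$.
- Braverman, Khot, Kindler and Minzer [5] obtained $\widetilde O(n^3\sqrt d/\varepsilon^2)$, and Black, Chakrabarty and Seshadhri [3] obtained $\widetilde O(n\sqrt d/\varepsilon^2)$. These bounds are polynomial in $n$, so they do not imply Theorem 1.
- Black, Chakrabarty and Seshadhri [4] obtained $d^{1/2+O(1/\log\log d)}/\varepsilon^2$ for all $n$. Their proof starts from the hypergrid Talagrand inequality of [3] and adds a flow-based analysis of violation subgraphs. This is the best bound I know of, and it is the one listed in November 2026 in [14].

### What is new

The main contribution is the proof. It consists of four lemmas and uses none of the machinery above. Its only outside ingredients are textbook facts: Cauchy–Schwarz, Jensen, the basic properties of projection onto a convex set, and the nonnegativity of relative entropy. It establishes the following bound, from which Theorem 1 follows by arithmetic.

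**Theorem 2.** *Let $H=1+\frac12+\dots+\frac1n$. There is a tester making $O(\min\{Q_1,Q_2\})$ queries, where*
$$Q_1=\frac{dH}{\varepsilon},\qquad Q_2=\frac{\sqrt d\,H^{3/2}\log^2(dH/\varepsilon)}{\varepsilon^2}.$$

The bound $Q_1$ was known [7, 8], and the bound $Q_2$ is new. A small change to one lemma (Section 6, not needed for Theorem 1) removes $n$ altogether. This replaces the factor $d^{o(1)}$ of [4] by a polylogarithm.

**Theorem 3.** *There is a tester making $O\big(\sqrt d\,\varepsilon^{-2}\log^{7/2}(d/\varepsilon)\big)$ queries.*

### Outline and credits

Let $g(x)$ be the average of $f$ along a short random upward path from $x$. Suppose that our test rarely rejects. Then $g$ is close to $f$ (Lemma 5), and the squared decreases of $g$ along coordinate lines have a small weighted sum (Lemma 7). A Poincaré inequality (Lemma 4) shows that $g$, and hence $f$, is close to monotone.

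Directed $L^2$ Poincaré inequalities were proved using heat flows by Ferreira Pinto [15] on $[0,1]^d$, and by Fei and Ferreira Pinto [16] on the hypercube. We prove ours by repairing one coordinate at a time, as in [6, 7], with projection in place of sorting. Its one-dimensional step adapts an interval argument from sortedness testing [17]. Path tests come from [10, 11], and comparisons at many distance scales from [17, 7, 8]. Shifted pairs of query points appear in [4]. Lemma 6 is a form of Chang's lemma, with the entropy proof of [18, 19].

## 2. The two tests

Let $\kappa(h)=1/(hH)$, a probability distribution on $h\in[n]$. For $x,y\in[n]^d$, write $x\to y$ if $y=x+he_i$ for some $i\in[d]$ and $h\ge1$. In that case put $w(x,y)=\kappa(h)$. Note that $\sum_{y:x\to y}w(x,y)\le d$.

> **Edge test.** Choose $x\in[n]^d$ and $i\in[d]$ uniformly, and $h\sim\kappa$. Reject if $x_i+h\le n$ and $f(x)>f(x+he_i)$.

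The *random path* $(Z_s)_{0\le s\le1}$ from $x$ is defined as follows. For each coordinate $i$, draw a jump $h_i\sim\kappa$ and a uniform time $T_i\in(0,1]$, all independently. Set
$$(Z_s)_i=\begin{cases}x_i+h_i&\text{if }T_i\le s\text{ and }x_i+h_i\le n,\\ x_i&\text{otherwise.}\end{cases}$$

Let $p$ be the largest power of $1/2$ satisfying
$$p\le\frac{\varepsilon}{100\sqrt{dH}}.$$
Call the numbers $1,\frac12,\frac14,\dots,p$ *scales*. There are $\ell=1+\log_2(1/p)=O(\log(dH/\varepsilon))$ of them.

> **Path test.** Choose $x\in[n]^d$, a time $t\in[p,2p]$ and a scale $\eta$, uniformly and independently. Draw a random path from $x$. Reject if $f(x)>f(Z_t)$ or $f(Z_{t-\eta p})>f(Z_t)$.

Each test makes at most three non-adaptive queries and never rejects a monotone function.

## 3. A directed Poincaré inequality

For $u:[n]^d\to\mathbb R$, let $\|u\|^2=\mathbb E_x\,u(x)^2$ with $x$ uniform. Let $\operatorname{dist}(u)$ be the distance in this norm from $u$ to the monotone real functions. Write $z_+=\max\{z,0\}$, and define
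$$\mathcal E(u)=\mathbb E_x\sum_{y:x\to y}w(x,y)\,\big(u(x)-u(y)\big)_+^2 .$$

**Lemma 4.** $\operatorname{dist}(u)^2\le 2H\,\mathcal E(u)$.

*Proof.* **Step 1: one dimension.** For $u:[n]\to\mathbb R$, define $R,S\ge0$ by
$$R(a)^2=\sum_{c>a}\frac{(u(a)-u(c))_+^2}{c-a},\qquad S(b)^2=\sum_{c<b}\frac{(u(c)-u(b))_+^2}{b-c}.$$
For $a\le b$, average the identity $u(a)-u(b)=(u(a)-u(c))+(u(c)-u(b))$ over $c\in\{a,\dots,b\}$. Both $c-a$ and $b-c$ are at most the number of terms, so Cauchy–Schwarz gives
$$u(a)-u(b)\le R(a)+S(b).\tag{1}$$
Thus the nondecreasing function $v(b)=\max_{a\le b}\,(u(a)-R(a))$ satisfies $u-R\le v\le u+S$. Hence
$$\|u-v\|^2\le\|R\|^2+\|S\|^2=2H\,\mathcal E(u).$$

**Step 2: projection preserves order.** Let $P$ be the Euclidean projection of $\mathbb R^n$ onto the closed convex set of nondecreasing vectors. We claim that $u\le u'$ implies $Pu\le Pu'$.

Put $v=Pu$ and $v'=Pu'$. Then $(v,v')$ is the unique pair of nondecreasing vectors minimizing $\|u-v\|^2+\|u'-v'\|^2$. The vectors $\min(v,v')$ and $\max(v,v')$ are also nondecreasing, and this pair does at least as well. Indeed, swapping the entries at a position $a$ with $v(a)>v'(a)$ changes the sum of squared errors by
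$$-2\,(u'(a)-u(a))\,(v(a)-v'(a))\le0.$$
By uniqueness $v=\min(v,v')$, which proves the claim.

**Step 3: $d$ dimensions.** Let $P_i$ apply $P$ on every line in direction $i$. This is the projection onto the functions that are nondecreasing in coordinate $i$. By Step 2, applied to parallel lines, $P_i$ preserves monotonicity in each other coordinate. So $P_d\cdots P_1u$ is monotone.

For any $u$ and $v$, expanding both sides verifies the identity
$$\|u-v\|^2+\|u-P_iu\|^2-\|u-P_iv\|^2=\|(v-P_iv)-(u-P_iu)\|^2-2\langle v-P_iv,\;P_iu-P_iv\rangle .$$
The inner product is at most $0$, because $P_iv$ is the point nearest to $v$ in a convex set containing $P_iu$. Therefore
$$\|u-P_iv\|^2\le\|u-v\|^2+\|u-P_iu\|^2 .$$
Taking $v=P_{i-1}\cdots P_1u$ for $i=1,\dots,d$ gives
$$\operatorname{dist}(u)^2\le\sum_{i=1}^d\|u-P_iu\|^2.\tag{2}$$
By Step 1, applied on every line, the right side is at most $2H\,\mathcal E(u)$. ∎

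## 4. Averaging along the path

Fix $f:[n]^d\to\{0,1\}$, and let $\rho$ be the probability that the path test rejects it. Define
$$g(x)=\mathbb E\,f(Z_t),$$
where the path starts at $x$ and $t$ is uniform in $[p,2p]$. This section uses nothing about $\kappa$ except that it is a probability distribution on $[n]$.

**Lemma 5.** $\|f-g\|^2\le2\rho+2p\sqrt d$.

*Proof.* Let the starting point $x$ be uniform. By Jensen's inequality,
$$\|f-g\|^2\le\Pr[f(x)\ne f(Z_t)]=2\Pr[f(x)>f(Z_t)]+\mathbb E f(Z_t)-\mathbb E f(x).$$
The first term on the right is at most $2\rho$.

Now fix $t\le 2p$. The coordinates of $Z_t$ are independent. In each coordinate, a given value $a\in[n]$ loses probability mass at most $t/n$ and gains at most $t/n$. So it has probability $(1+\theta_a)/n$, where $|\theta_a|\le t$ and $\sum_a\theta_a=0$. As $dt^2\le1$, the density $\pi$ of $Z_t$ with respect to the uniform distribution satisfies
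$$\|\pi-1\|^2=\|\pi\|^2-1\le(1+t^2)^d-1\le2dt^2.$$
Hence $\mathbb E f(Z_t)-\mathbb E f(x)=\langle f-\tfrac12,\pi-1\rangle\le t\sqrt d\le2p\sqrt d$. ∎

Let $\varphi(q)=q\,(1+\ln(1/q))$, with $\varphi(0)=0$. This function is increasing and concave on $[0,1]$. The next lemma says that a rare event cannot depend noticeably on many independent variables.

**Lemma 6.** *Let $\xi_1,\dots,\xi_d$ be independent random variables with finite supports, and let $A$ be any event on the same probability space. Then*
$$\sum_{i}\sum_h\Pr[\xi_i=h]\Big(\sqrt{\Pr[A\mid\xi_i=h]}-\sqrt{\Pr[A]}\Big)^2\le\varphi(\Pr[A]).$$

*Proof.* We may assume $q=\Pr[A]>0$. Let $\mu$ be the law of $(\xi_1,\dots,\xi_d)$ and $\nu$ its law given $A$, with marginals $\mu_i$ and $\nu_i$. Write $\mathrm{KL}(\nu\|\mu)=\sum\nu\ln(\nu/\mu)$. Then
$$\ln\frac1q\ \ge\ \mathrm{KL}(\nu\|\mu)\ \ge\ \sum_i\mathrm{KL}(\nu_i\|\mu_i)\ \ge\ \sum_i\sum_h\Big(\sqrt{\nu_i(h)}-\sqrt{\mu_i(h)}\Big)^2 .$$
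The first inequality holds because $\nu\le\mu/q$. In the second, the difference of the two sides is $\mathrm{KL}(\nu\|\prod_i\nu_i)\ge0$. The third follows from $\ln z\ge2(1-z^{-1/2})$. Now multiply by $q$ and substitute $q\,\nu_i(h)=\mu_i(h)\Pr[A\mid\xi_i=h]$. ∎

We now come to the main step. If $g(x)$ noticeably exceeds $g(y)$, then the jump $x\to y$ must affect the comparison of $f(Z_{t-\eta p})$ with $f(Z_t)$. Lemma 6 limits how many jumps can do this.

**Lemma 7.** $\displaystyle \mathcal E(g)\le144\,dp^2+\frac{1800\,\ell}{p}\,\varphi(\rho)$.

*Proof.* Fix the starting point $x$. Probabilities are over the path and $t$, and $y$ ranges over the points with $x\to y$. For each scale $\eta$ and each $y$, put
$$D_\eta=f(Z_{t-\eta p})-f(Z_t),\qquad \rho_\eta=\Pr[D_\eta=1],\qquad \alpha_y=g(x)-g(y)-4p.$$
For $y=x+he_i$, let $M_{y,\eta}$ be the event that $h_i=h$ and $T_i\in(t-\eta p,\,t]$. In words, this jump happens between the two compared points. We need three facts.

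*First*, the times $t-\eta p$ and $t$ are independent of the path, and their laws are at total variation distance $\eta$. So
$$\mathbb E[D_\eta]\ge-\eta.\tag{3}$$

*Second*, $M_{y,\eta}$ has probability $\eta p\,w(x,y)$ whatever the values of $t$ and $(h_j,T_j)_{j\ne i}$. Conditioning on it therefore leaves their joint law unchanged. Given $M_{y,\eta}$, the point $Z_{t-\eta p}$ is distributed as on a path from $x$ with coordinate $i$ frozen. Likewise, $Z_t$ is distributed as on a path from $y$ with coordinate $i$ frozen. Freezing one coordinate changes either point with probability at most $\Pr[T_i\le 2p]=2p$. Thus
$$\mathbb E[f(Z_{t-\eta p})\mid M_{y,\eta}]\ge\mathbb E f(Z_{t-\eta p})-2p,\qquad \mathbb E[f(Z_t)\mid M_{y,\eta}]\le g(y)+2p.$$
Since $\mathbb E f(Z_t)=g(x)$, subtracting gives
$$\mathbb E[D_\eta\mid M_{y,\eta}]\ge\mathbb E[D_\eta]+\alpha_y.\tag{4}$$

*Third*, let $\xi_i=h_i$ if $T_i\in(t-\eta p,t]$, and $\xi_i=0$ otherwise. Given $t$, these variables are independent, with laws that do not depend on $t$. So they are independent unconditionally. By Lemma 6, for every scale $\eta$ and every event $A$,
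$$\sum_y w(x,y)\cdot\eta\Big(\sqrt{\Pr[A\mid M_{y,\eta}]}-\sqrt{\Pr[A]}\Big)^2\le\frac{\varphi(\Pr[A])}{p}.\tag{5}$$
Call the factor multiplying $w(x,y)$ the *score* of $y$ for $(\eta,A)$.

Let $\Phi=\sum_\eta\varphi(\rho_\eta)$, and let $\sigma$ be the smallest scale with $\sigma\ge\max_\eta\rho_\eta$. We show that each $y$ with $\alpha_y\ge8p$ has a score of order at least $\alpha_y^2$.

**Case 1: $\alpha_y\ge8\sigma$.** Take the scale $\eta\in(\alpha_y/4,\alpha_y/2]$, which exists because $8p\le\alpha_y\le1$. Take $A=\{D_\eta=1\}$. By (3) and (4),
$$\Pr[A\mid M_{y,\eta}]\ge\alpha_y-\eta\ge\alpha_y/2,\qquad\text{while}\qquad\Pr[A]\le\sigma\le\alpha_y/8.$$
So the score is at least $\eta\alpha_y/8\ge\alpha_y^2/32$. Summing (5) over all scales, the points in this case satisfy
$$\sum w(x,y)\,\alpha_y^2\le32\,\Phi/p.$$

**Case 2: $8p\le\alpha_y<8\sigma$.** Take the scale $\sigma$. By (3), each of the events $\{D_\sigma=1\}$ and $\{D_\sigma=-1\}$ has probability at most $2\sigma$. By (4), conditioning on $M_{y,\sigma}$ changes the probability of one of them by at least $\alpha_y/2$. Now $\alpha_y/2<4\sigma$, and the square root has slope at least $1/(2\sqrt{6\sigma})$ on $[0,6\sigma]$. So the score for that event is at least
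$$\sigma\Big(\frac{\alpha_y/2}{2\sqrt{6\sigma}}\Big)^2=\frac{\alpha_y^2}{96}.$$

If this case occurs at all, then $\sigma>p$, so by minimality some $\rho_\eta$ exceeds $\sigma/2$. Each of the two events $A$ then has $\Pr[A]\le4\rho_\eta$, and concavity gives $\varphi(\Pr[A])\le4\varphi(\rho_\eta)\le4\Phi$. Applying (5) to both events, the points in this case satisfy
$$\sum w(x,y)\,\alpha_y^2\le96\cdot2\cdot4\,\Phi/p=768\,\Phi/p.$$

**Conclusion.** In both cases $g(x)-g(y)\le\frac32\alpha_y$. Every remaining $y$ has $g(x)-g(y)<12p$, and the total weight is at most $d$. Hence
$$\sum_yw(x,y)\big(g(x)-g(y)\big)_+^2\le144\,dp^2+\frac94\cdot\frac{800\,\Phi}{p}.$$
Finally, average over $x$. The mean of $\rho_\eta$ over $x$ and $\eta$ is at most $\rho$, so Jensen's inequality gives $\mathbb E_x\Phi\le\ell\,\varphi(\rho)$. ∎

## 5. Proofs of Theorems 2 and 1

*Proof of Theorem 2.* Let $f$ be $\varepsilon$-far. If $v$ is a monotone real function, then $\mathbf 1[v\ge\frac12]$ is monotone, and $|f-v|\ge\frac12$ wherever it differs from $f$. So $\operatorname{dist}(f)^2\ge\varepsilon/4$.

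The edge test rejects with probability exactly $\mathcal E(f)/d$. By Lemma 4, this is at least $\varepsilon/(8dH)=\Omega(1/Q_1)$.

For the path test, use $\operatorname{dist}(f)^2\le2\|f-g\|^2+2\operatorname{dist}(g)^2$. Lemmas 4, 5 and 7 give
$$\frac\varepsilon8\ \le\ 2\rho+\big(2p\sqrt d+288\,Hdp^2\big)+\frac{3600\,H\ell}{p}\,\varphi(\rho).\tag{6}$$
By the choice of $p$, the term in parentheses is at most $\varepsilon/20$. As $\rho\le\varphi(\rho)$, it follows that
$$\varphi(\rho)=\Omega\Big(\frac{\varepsilon p}{H\ell}\Big).$$
This is $\Omega(p^5)$, because $\varepsilon\ge p$, $H\le p^{-2}$ and $\ell\le p^{-1}$. Since $\varphi(\rho)\le2\sqrt\rho$, we get $\ln(1/\rho)=O(\ell)$. Therefore
$$\rho=\frac{\varphi(\rho)}{1+\ln(1/\rho)}=\Omega\Big(\frac{\varepsilon p}{H\ell^2}\Big)=\Omega(1/Q_2).$$
The tester runs $O(\min\{Q_1,Q_2\})$ independent copies of each test and rejects if any copy rejects. ∎

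*Proof of Theorem 1.* If $\varepsilon\le d^{-1/2}$, then $Q_1\le d^{5/6}\varepsilon^{-4/3}H$. Otherwise $\log(dH/\varepsilon)=O(H^{1/4}\log d)$, and
$$\min\{Q_1,Q_2\}\le Q_1^{2/3}Q_2^{1/3}=d^{5/6}\varepsilon^{-4/3}H^{7/6}\log^{2/3}(dH/\varepsilon).$$
Since $H=O(\log n)$, in both cases the number of queries is
$$O\big(d^{5/6}\,\log^{2/3}d\;\log^{4/3}n\;\varepsilon^{-4/3}\big),$$
which is within the bound of Theorem 1. ∎

**Remark.** Theorem 1.2 of [1] states the result as a lower bound on the rejection probability of a particular two-query test. Our query distribution is different, but it gives a result of that form too. Choose at random among the edge test and the two comparisons of the path test. This two-query test rejects every $\varepsilon$-far function with probability $\Omega\big(\varepsilon^{4/3}/(d^{5/6}\log^{2/3}d\,\log^{4/3}n)\big)$, which is at least the bound stated there.

## 6. Removing the dependence on $n$

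*Proof of Theorem 3.* We give less weight to very short jumps. Let $m=\lceil\varepsilon n/(200d)\rceil$, and redefine
$$H=\sum_{h=1}^n\frac1{\max\{h,m\}},\qquad\kappa(h)=\frac1{H\max\{h,m\}}.$$
Then $1\le H\le1+\ln(n/m)\le1+\ln(200d/\varepsilon)$. Define $w$, $\mathcal E$, $p$ and the path test from these as before. Section 4 is unchanged. In place of Lemma 4, we claim that every $u:[n]^d\to[0,1]$ satisfies
$$\operatorname{dist}(u)^2\le2H\,\mathcal E(u)+\varepsilon/100.\tag{7}$$

Consider one line, $u:[n]\to[0,1]$. Define $R$ and $S$ as in Lemma 4, but with denominators $\max\{c-a,m\}$ and $\max\{b-c,m\}$. The proof of (1) still works whenever $b-a+1\ge m$.

Put $v(b)=\max_{1\le a\le b}\,(u(a)-R(a))_+$, with $v(b)=0$ for $b\le0$. This function is nondecreasing and takes values in $[0,1]$. For $b\in[n]$ it satisfies
$$v(b)\ge u(b)-R(b),\qquad v(b-m+1)\le u(b)+S(b).$$
With $\Delta(b)=v(b)-v(b-m+1)\ge0$, this says $-R\le v-u\le S+\Delta$. Since $|v-u|\le1$ and $z\mapsto z^2$ is $2$-Lipschitz on $[0,1]$,
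$$(v-u)^2\le R^2+S^2+2\Delta.$$
The sum $\sum_{b=1}^n\Delta(b)$ telescopes to at most $m-1$. So on each line
$$\|u-v\|^2\le2H\,\mathcal E(u)+\frac{2(m-1)}n\le2H\,\mathcal E(u)+\frac{\varepsilon}{100d},$$
and (2) gives (7).

Applying (7) to $g$ adds $\varepsilon/100$ to the right side of (6). As $\frac1{20}+\frac1{100}<\frac18$, the same calculation gives
$$\rho=\Omega\Big(\frac{\varepsilon^2}{\sqrt d\,H^{3/2}\ell^2}\Big).$$
Now both $H$ and $\ell$ are $O(\log(d/\varepsilon))$. Repeating the path test $O\big(\sqrt d\,\varepsilon^{-2}\log^{7/2}(d/\varepsilon)\big)$ times proves the theorem. ∎
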